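\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{The sampling threshold for list coloring with bounded color degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose every vertex of an $n$-vertex graph has a list of $s$ colors, and shares each of these colors with at most $d$ of its neighbors. Reed and Sudakov showed that a coloring from the lists exists once $s\ge(1+o(1))d$. We show that the threshold for sampling and approximately counting such colorings is
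\[
s=(e+o(1))d .
\]
Above it the Glauber dynamics has relaxation time $O(n)$ and there is an FPRAS. Below it the dynamics can take exponential time and approximate counting is NP-hard. The same holds for correspondence colorings and for independent transversals in graphs of small local degree.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $G$ be a graph on $n$ vertices and $L=(L_v)$ an assignment of lists of colors to its vertices. An \emph{$L$-coloring} is a proper coloring in which each $v$ gets a color from $L_v$. The \emph{color degrees} of $(G,L)$ are the numbers
\[
|\{w\sim v:\gamma\in L_w\}|\qquad(v\in V(G),\ \gamma\in L_v).
\]
For the existence of colorings, color degrees are asymptotically as good as degrees. This is the following theorem of Reed and Sudakov \cite{RS}.

\begin{thm}\label{TRS}
For fixed $\eps>0$ and large $d$, if all color degrees are at most $d$ and all lists have size at least $(1+\eps)d$, then $G$ has an $L$-coloring.
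\end{thm}

Our question is how long the lists must be if we want a uniformly random $L$-coloring, or an estimate of the number of $L$-colorings.

With the maximum degree $\Delta$ in place of $d$, and a common list of $q$ colors, this is a much-studied problem going back to Jerrum \cite{Jerrum}. The usual algorithm is the \emph{Glauber dynamics}, which repeatedly picks a uniform vertex and gives it a uniform color from those its neighbors allow. Jerrum proved that it mixes rapidly for $q>2\Delta$, and Vigoda \cite{Vigoda} for $q>11\Delta/6$. Very recently Boban et al.\ \cite{Boban} reached $(1+o(1))\Delta$, and Mizgerd \cite{Mizgerd} (and independently Shao and Shi; see \cite{Mizgerd}) reached the conjectured $\Delta+2$. Approximate counting is NP-hard for $3\le q<\Delta$ \cite{GSV,GGHSV}. So in terms of degrees, sampling becomes easy at about the point where colorings are guaranteed to exist.

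These algorithmic results need lists longer than the degrees. They therefore do not cover the setting of Theorem~\ref{TRS}, in which a vertex with a list of size $s$ may share colors with $sd$ neighbors. We determine the threshold in that setting, and find that it exceeds the existence threshold by a factor $e$.

\begin{thm}\label{Tup}
For each $\eps\in(0,1]$ there is a $d_0$ for which the following holds. If $d\ge d_0$, all color degrees are at most $d$, and all lists have size $s\ge(e+\eps)d$, then the Glauber dynamics on $L$-colorings has relaxation time $O(n/\eps)$. There is an FPRAS\footnote{Fully polynomial randomized approximation scheme.} for the number of $L$-colorings of such instances.
\end{thm}

\noindent
Here $d$ may grow with $n$, and the exponent in the running time does not depend on $d$. The mixing time is then $O(\eps^{-1}n^2\log s)$.

\begin{thm}\label{Tdown}
Fix integers $d\ge3$ and $2\le s\le e(d-1)+1$, and consider instances with lists of size $s$ and color degrees at most $d$.

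\noindent{\rm(a)} For some $\xi>0$ it is NP-hard to approximate the number of $L$-colorings within a factor $e^{\xi n}$.

\noindent{\rm(b)} If $d$ exceeds an absolute constant, there are arbitrarily large instances on which the Glauber dynamics has relaxation time at least exponential in $n$.
\end{thm}

We prove Theorem~\ref{Tup} in a more general form. Let $H$ be a graph whose vertex set is partitioned into independent sets $V_1,\ldots,V_n$, the \emph{parts}. An \emph{independent transversal} is an independent set with one vertex in each part. The \emph{local degree} of $H$ is the largest number of neighbors that a vertex has in a single part. Loh and Sudakov \cite{LS} extended Theorem~\ref{TRS} to independent transversals in graphs of maximum degree $d$ and local degree $o(d)$. The Glauber dynamics now resamples the vertex chosen in a uniformly random part.

\begin{thm}\label{Tmain}
For each $\eps\in(0,1]$ there are $c>0$ and $d_0$ for which the following holds. Let $d\ge d_0$, and let $H$ have maximum degree at most $d$, local degree at most $cd/\log d$, and
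\[
(e+\eps)d\le|V_i|\le s\qquad\forall i\in[n].
\]
Then the Glauber dynamics on independent transversals has relaxation time at most $80sn/(\eps d)$.
\end{thm}

\begin{cor}\label{Cmain}
Under the hypotheses of Theorem~\ref{Tmain}:

\noindent{\rm(a)} there are at least $d^n$ independent transversals, and a uniformly chosen one contains any given $t$ vertices with probability at most $d^{-t}$;

\noindent{\rm(b)} there is an FPRAS for the number of independent transversals.
\end{cor}

For Theorem~\ref{Tup}, let $H$ have parts $\{v\}\times L_v$, with $(v,\gamma)\sim(w,\gamma)$ whenever $v\sim w$. Its degrees are the color degrees and its local degree is at most $1$, so we may apply the last two statements with $d$ increased to $s/(e+\eps)$. The same argument applies to correspondence colorings.

Section~\ref{Sketch} explains where the constant $e$ comes from and outlines the rest of the paper.

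\section{Sketch}\label{Sketch}

Given an independent transversal $I$, call a vertex \emph{free} if it has no neighbor in $I$, and let $a_i$ be the number of free vertices in $V_i$. We work with the continuous-time chain in which each free vertex, at rate $1$, replaces the current vertex of its part. The proof of Theorem~\ref{Tmain} has two halves.

\medskip\noindent
\textbf{Pairs.} We bound the spectral gap by expanding the square of the generator. This is the Bochner method, developed for particle systems by Boudou, Caputo, Dai Pra and Posta \cite{BCDP} and recently applied to colorings in, e.g., \cite{CL,Boban,Mizgerd}. The diagonal term for $V_i$ carries a factor $a_i$, and the cross terms involving $V_i$ cost a total of about $d$. So we would be done if $a_i$ always exceeded $d$ by a constant factor.

A direct use of Cauchy--Schwarz would cost $2d$ here. To get $d$ we show that, on a pair of parts, a function is close to a sum of two functions of one variable, up to an error paid for by its second differences. These appear in the expansion with a positive sign.

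\medskip\noindent
\textbf{Starvation.} Heuristically, if every part has about $d$ free vertices or more, then a vertex gains neighbors in $I$ at rate at most $d$ and loses each of them at rate at least $d$. Its number of neighbors in $I$ is then dominated by a Poisson variable of mean $1$, so it is free with probability at least $1/e$. The assumption is thus self-consistent when the parts have size above $ed$.

There is no such bound in the worst case, since $a_i$ can equal $1$. When $n$ is very large we must even expect some parts of a typical transversal to be ``starved.'' We show that a function concentrated on the transversals starving a given part has a large Dirichlet form. Applied to the gradients in the Bochner expansion, this charges the starved terms to the second differences.

The proof uses a Lyapunov function. Its main point is that a slow part harms others only through its current vertex, which has at most $d$ neighbors, and that this harm is smaller than the part's own rate of recovery. Summing over suitable clusters around the given part makes the estimate independent of $n$.

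\medskip
Section~\ref{Prelim} collects the tools we use. Section~\ref{Gap} derives Theorem~\ref{Tmain} and Corollary~\ref{Cmain} from two lemmas, one for each half, and these are proved in Sections~\ref{Pairs} and \ref{Starve}. Theorem~\ref{Tdown} is proved in Section~\ref{Hard}, which does not depend on the others.

\medskip\noindent
\textbf{Usage.} Logarithms are natural, and $d$ need not be an integer except in Theorem~\ref{Tdown}. In Sections~\ref{Gap}--\ref{Starve}, $\sim$ and $N(\cdot)$ refer to $H$, and $d$ is large in terms of $\eps$. We set
\[
\delta=\eps/20,\qquad c=\delta^2/8000,\qquad \mu=cd/\log d,
\]
so $\mu$ bounds the local degree. Constants implicit in $O(\cdot)$ are absolute.

\section{Preliminaries}\label{Prelim}

The first assertion below is due to Haxell \cite{Haxell}, and the second to Buys, Kang and Ozeki \cite{BKO}.

\begin{thm}\label{TBKO}
If $H$ has maximum degree at most $d$ and all parts have size at least $2d+1$, then $H$ has an independent transversal. Any two independent transversals are joined by a sequence of independent transversals in which consecutive terms differ in one part.
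\end{thm}

For a finite graph on a set $\Omega$ of states, write $\cL f(I)=\sum_{I'}(f(I')-f(I))$, where $I'$ runs over the neighbors of $I$. The next lemma is the standard way of using a Lyapunov function (see e.g.\ \cite{BBCG}).

\begin{lemma}\label{LLyap}
For any $\Phi:\Omega\to(0,\infty)$ and $g:\Omega\to\mathbb R$,
\[
\sum_I\frac{-\cL\Phi(I)}{\Phi(I)}\,g(I)^2\le\sum_{\{I,I'\}}(g(I)-g(I'))^2,
\]
where the last sum is over edges.
\end{lemma}

\begin{proof}
With $t=\Phi(I')/\Phi(I)$, the edge $\{I,I'\}$ contributes $(1-t)g(I)^2+(1-1/t)g(I')^2$ to the left side, and $tg(I)^2+g(I')^2/t\ge2g(I)g(I')$.
\end{proof}

We also use the familiar fact that a digraph with out-degrees at most $D$ has at most $(eD)^t$ out-trees with $t$ vertices and a given root.

\section{The gap}\label{Gap}

Let $\Omega$ be the set of independent transversals, with two of them adjacent if they differ in one part. Let $\E$ be expectation under the uniform distribution on $\Omega$.

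For $I\in\Omega$, let $I_i$ be its vertex in $V_i$, let $A_i$ be the set of free vertices of $V_i$, and let $a_i=|A_i|$. Note that $I_i\in A_i$, and that $A_i$ is determined by $I\sm V_i$. Say $V_i$ is \emph{starved} if
\[
a_i<(1+\delta)d,
\]
and let $\chi_i$ be the indicator of this event.

For $x\in A_i$, let $I^x$ be $I$ with $I_i$ replaced by $x$. For $f:\Omega\to\mathbb R$, set
\[
\nabla_xf=f(I^x)-f(I),\qquad u_x=f(I^x)-\frac1{a_i}\sum_{z\in A_i}f(I^z),\qquad e_i=\sum_{x\in A_i}u_x^2 .
\]
Then $\cL f=\sum_i\sum_{x\in A_i}\nabla_xf$, and $e_i/a_i$ is the variance of $f$ given $I\sm V_i$. Given $I\sm V_i$, the $u_x$ are fixed, $\nabla_xf=u_x-u_{I_i}$, and $u_{I_i}$ has mean zero. Hence
\begin{equation}\label{one}
\E\Big[\sum_{x\in A_i}(\nabla_xf)^2\,\Big|\,I\sm V_i\Big]=2e_i,\qquad
\E\Big[\Big(\sum_{x\in A_i}\nabla_xf\Big)^2\,\Big|\,I\sm V_i\Big]=a_ie_i .
\end{equation}
In particular $\cE:=-\E[f\cL f]=\sum_i\E e_i$. Set $\cE^*=\sum_i\E[\chi_ie_i]$.

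For $i\ne j$, let
\[
Q_{ij}=\E\sum_{\substack{x\in A_i,\,y\in A_j\\x\not\sim y}}\nabla_xf\,\nabla_yf,\qquad
R_{ij}=\E\sum_{\substack{x\in A_i,\,y\in A_j\\x\sim y}}\nabla_xf\,\nabla_yf .
\]
Then, summing over ordered pairs,
\begin{equation}\label{bochner}
\E(\cL f)^2=\sum_i\E[a_ie_i]+\sum_{i\ne j}(Q_{ij}+R_{ij}).
\end{equation}
In a term of $Q_{ij}$, all four of $I,I^x,I^y,I^{xy}$ belong to $\Omega$. Averaging over which of them serves as the starting point gives
\begin{equation}\label{square}
Q_{ij}=\frac14\,\E\sum_{\substack{x\in A_i,\,y\in A_j\\x\not\sim y}}\big(f(I^{xy})-f(I^x)-f(I^y)+f(I)\big)^2\ge0 .
\end{equation}
Let $Q=\sum_{i\ne j}Q_{ij}$. Finally, with $d_j(x)=|N(x)\cap V_j|$, let
\[
U_{ij}=\E\sum_{x\in A_i}d_j(x)u_x^2,\qquad
T_{ij}=\E\sum_{x\in A_i}d_j(x)(\nabla_xf)^2,
\]
and let $T^*_{ij}$ be $T_{ij}$ with an extra factor $\chi_i$ inside the expectation.

\begin{lemma}\label{Lpairs}
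For fixed $\eta>0$, large $d$, and any $i\ne j$,
\[
R_{ij}\ge-\tfrac12(U_{ij}+U_{ji})-\eta(T_{ij}+T_{ji}+Q_{ij})-\eta^{-1}(T^*_{ij}+T^*_{ji}).
\]
\end{lemma}

\begin{lemma}\label{Lstarve}
Let $o\in[n]$, and let $S$ be a set of vertices with at most $2\mu$ in each part. Let $\Omega'$ be the set of independent transversals of $(V_j:j\ne o)$ that avoid $S$. Then for any $g:\Omega'\to\mathbb R$,
\[
2d\log d\sum_{J\in\Omega'}\chi_o(J)g(J)^2\le\sum_{\{J,J'\}}(g(J)-g(J'))^2+\sum_{J\in\Omega'}g(J)^2,
\]
where $\{J,J'\}$ runs over the pairs from $\Omega'$ that differ in one part.
\end{lemma}

\noindent
(Here $\chi_o(J)=1$ if fewer than $(1+\delta)d$ vertices of $V_o$ have no neighbor in $J$.) We assume these lemmas for the rest of this section.

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Since $\sum_jd_j(x)\le d$, \eqref{one} gives
\[
\sum_{i\ne j}U_{ij}\le d\cE,\qquad\sum_{i\ne j}T_{ij}\le2d\cE,\qquad\sum_{i\ne j}T^*_{ij}\le2d\cE^* .
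\]
Also $a_i\ge(1+\delta)d-2d\chi_i$. So \eqref{bochner} and Lemma~\ref{Lpairs}, with $\eta=\delta/8$, give
\begin{equation}\label{almost}
\E(\cL f)^2\ge\tfrac12\delta d\,\cE+\tfrac12Q-(2+32/\delta)\,d\,\cE^* .
\end{equation}

To bound $\cE^*$, take $o\in[n]$ and $\alpha,x\in V_o$, and apply Lemma~\ref{Lstarve} with
\[
S=N(\alpha)\cup N(x),\qquad g(J)=f(J\cup\{x\})-f(J\cup\{\alpha\}).
\]
Sum over $o,\alpha,x$ and divide by $|\Omega|$. For a given $o$, the triples $(\alpha,x,J)$ correspond to the pairs $(I,x)$ with $I\in\Omega$ and $x\in A_o$, via $I=J\cup\{\alpha\}$. The neighbors of $J$ in $\Omega'$ are obtained by inserting a vertex $y\in A_j$ with $j\ne o$ and $y\not\sim x$. So by \eqref{one} and \eqref{square} the three sums in the lemma become $2\cE^*$, $2Q$ and $2\cE$, and
\[
d\,\cE^*\le\frac{Q+\cE}{2\log d}.
\]
For large $d$, \eqref{almost} now yields
\[
\E(\cL f)^2\ge\tfrac14\delta d\,\cE .
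\]

Applying this to eigenfunctions shows that each nonzero eigenvalue of $-\cL$ is at least $\delta d/4$. By Theorem~\ref{TBKO} the kernel of $\cL$ consists of the constants, so $\cE\ge(\delta d/4)\Var f$.

The transition matrix of the Glauber dynamics is an average of projections, so is positive semidefinite. Its Dirichlet form is $n^{-1}\sum_i\E[e_i/a_i]\ge\cE/(sn)$. Its relaxation time is therefore at most $4sn/(\delta d)=80sn/(\eps d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cmain}]
Order the parts in any way, and let $Z_k$ be the number of independent transversals of the first $k$ of them (so $Z_0=1$). The hypotheses are inherited by these parts. The ratio $Z_k/Z_{k-1}$ is the mean of $a_k$ over the independent transversals of the first $k-1$ parts. By Lemma~\ref{Lstarve}, with $S=\emptyset$ and $g\equiv1$, the proportion of these that starve $V_k$ is at most $1/(2d\log d)$. Thus
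\[
Z_k/Z_{k-1}\ge d .
\]
So $Z_n\ge d^n$. Given $t$ vertices in distinct parts, we may put those parts last, and find that the proportion of transversals containing all $t$ is at most $Z_{n-t}/Z_n\le d^{-t}$. This proves (a).

For (b) we treat $k=1,\ldots,n$ in turn. From one independent transversal of the first $k-1$ parts, the Glauber dynamics produces nearly uniform ones in polynomial time. Each of these extends to $V_k$ with probability at least $1/2$, which supplies a starting state for the next round. Since $a_k$ lies in $[0,s]$ and has mean at least $d$, polynomially many samples estimate $Z_k/Z_{k-1}$ to any inverse-polynomial relative error. We output the product of the estimates.
\end{proof}

\section{Pairs}\label{Pairs}

Here we prove Lemma~\ref{Lpairs}. It is enough to do so conditionally on the vertices of $I$ outside $V_i\cup V_j$, and in this section $\E$ is the conditional expectation.

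Let $X\subseteq V_i$ and $Y\subseteq V_j$ consist of the vertices having no neighbor among the fixed ones, and let $a=|X|$, $b=|Y|$. Then $(\alpha,\beta)=(I_i,I_j)$ is uniform from the nonadjacent pairs in $X\times Y$; let $P$ be the number of these. Write $d(\cdot)$ for degree in the bipartite graph $H[X,Y]$, so $d(\cdot)\le\mu$.

Let $R(f)$ and $Q$ be the conditional versions of $R_{ij}$ and $Q_{ij}$. Let
\[
U_X(f)=\E\sum_{x\in A_i}d(x)u_x^2,\qquad T_X(f)=\E\sum_{x\in A_i}d(x)(\nabla_xf)^2,
\]
define $U_Y,T_Y$ similarly, and set $U=U_X+U_Y$, $T=T_X+T_Y$. As $d(x)\le d_j(x)$ and $d(y)\le d_i(y)$, it is enough to prove the lemma with these smaller quantities.

All of $U_X,U_Y,T_X,T_Y$ are positive semidefinite quadratic forms, and $U\le T$ by the observation preceding \eqref{one}. By Cauchy--Schwarz, for any $f,f'$,
\begin{equation}\label{CS}
\Big|\E\sum_{\substack{x\in A_i,\,y\in A_j\\x\sim y}}\nabla_xf\,\nabla_yf'\Big|\le\sqrt{T_X(f)T_Y(f')} .
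\end{equation}

If $a<d$, then $V_i$ is starved for every $(\alpha,\beta)$, and \eqref{CS} gives $R(f)\ge-\eta T_Y(f)-\eta^{-1}T_X(f)$, which is enough. The case $b<d$ is the same. So assume $a,b\ge d$, and set $p=\mu/d$, which tends to $0$. We will show
\begin{equation}\label{pairgoal}
|R(f)|\le\tfrac12U(f)+O(\sqrt p)\,(T(f)+Q).
\end{equation}

Call a function \emph{additive} if it has the form $(\alpha,\beta)\mapsto g(\alpha)+h(\beta)$. Write $f=f_0+r$, where $f_0$ is the orthogonal projection of $f$ on the additive functions.

\begin{claim}\label{Crem}
$T(r)\le8pQ$.
\end{claim}

\begin{claim}\label{Cadd}
$|R(f_0)|\le\frac12U(f_0)+O(\sqrt p)\,T(f_0)$.
\end{claim}

These imply \eqref{pairgoal}. Indeed, with $M=T(f)+Q$, we have $T(r)\le8pM$ and $T(f_0)=O(M)$. So by \eqref{CS} and $U\le T$, each of $R(f)-R(f_0)$ and $U(f)-U(f_0)$ is $O(\sqrt p)M$.

\begin{proof}[Proof of Claim~\ref{Crem}]
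Extend $r$ to $X\times Y$ by making it $0$ on adjacent pairs. Its row and column sums are then zero. So with $\square=r(x,y)-r(x,\beta)-r(\alpha,y)+r(\alpha,\beta)$,
\[
\sum_{\alpha,x\in X}\ \sum_{\beta,y\in Y}\square^2=4ab\sum r^2 .
\]
For a given $(\alpha,\beta)$, at most $3pab$ pairs $(x,y)$ have $x\sim\beta$, $\alpha\sim y$ or $x\sim y$. Also $\square^2$ is at most $4$ times the sum of the squares of its four terms. So the quadruples in which one of the four pairs is adjacent contribute at most $48pab\sum r^2$.

On the other quadruples, $\square$ is unchanged if we replace $r$ by $f$, so by \eqref{square} they contribute $4PQ$. Thus $Q\ge\frac12ab\,\E r^2$. On the other hand \eqref{one} gives $T_X(r)\le2\mu a\,\E r^2\le4pQ$, and likewise for $T_Y$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{Cadd}]
Subtracting a constant, we may write $f_0=g(\alpha)+h(\beta)$ with $\sum_Xg=\sum_Yh=0$. Let
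\[
\sigma^2=\frac1a\sum_{x\in X}g(x)^2,\qquad G_X=\sum_{x\in X}d(x)g(x)^2,\qquad S_X=\sum_{x\in X}d(x)\big(g(x)^2+\sigma^2\big),
\]
and define $G_Y,S_Y$ from $h$ in the same way. Note that $(1-p)ab\le P\le ab$.

We have
\[
P\cdot R(f_0)=\sum_{x\sim y}\ \sum_{\alpha,\beta}(g(x)-g(\alpha))(h(y)-h(\beta)),
\]
where the inner sum omits the pairs with $\alpha\sim\beta$, $\alpha\sim y$ or $\beta\sim x$. With nothing omitted, the right side would be $ab\sum_{x\sim y}g(x)h(y)$, which is at most $\frac12ab(G_X+G_Y)$ in absolute value.

An omitted term is at most $g(x)^2+g(\alpha)^2+h(y)^2+h(\beta)^2$ in absolute value. The sum of $g(x)^2$ over the omitted terms is at most $3pabG_X$. The sum of $g(\alpha)^2$ is at most $\mu bG_X$ over those with $\alpha\sim y$, and at most $2\mu a\sigma^2\sum_xd(x)$ over the rest. The same bounds hold for $h$. Hence
\begin{equation}\label{add1}
|R(f_0)|\le\tfrac12(G_X+G_Y)+O(p)(S_X+S_Y).
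\end{equation}

For any $\alpha,x\in X$, at least $(1-2p)b$ vertices $\beta\in Y$ are adjacent to neither. So
\begin{equation}\label{add2}
T_X(f_0)\ge\frac{1-2p}{a}\sum_{\alpha,x}d(x)(g(x)-g(\alpha))^2=(1-2p)S_X .
\end{equation}

Finally, for $f_0$ we have $u_x=g(x)-g_\beta$, where $g_\beta$ is the mean of $g$ on $X\sm N(\beta)$. By Cauchy--Schwarz, $|g_\beta|\le\sqrt{\mu a}\,\sigma/(a-\mu)\le2\sqrt p\,\sigma$. Therefore
\[
u_x^2\ge\max\big\{0,\ g(x)^2-2\sqrt p\,(g(x)^2+\sigma^2)\big\}.
\]
Each $x\in X$ lies in $A_i$ for at least $(1-p)^2ab$ of the nonadjacent pairs $(\alpha,\beta)$. So
\begin{equation}\label{add3}
U_X(f_0)\ge(1-p)^2(G_X-2\sqrt p\,S_X)\ge G_X-O(\sqrt p)S_X .
\end{equation}
The claim follows from \eqref{add1}--\eqref{add3} and the versions of \eqref{add2} and \eqref{add3} for $Y$.
\end{proof}

\section{Starvation}\label{Starve}

Here we prove Lemma~\ref{Lstarve}. In this section $\cL$ is the generator on $\Omega'$. By Lemma~\ref{LLyap} it is enough to find $\Phi:\Omega'\to(0,\infty)$ with
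\begin{equation}\label{goal}
-\cL\Phi/\Phi\ge(2d\log d)\,\chi_o-1 .
\end{equation}

\subsection{A potential for each part}
Let $m=\lceil(e+\eps)d\rceil$, so that $m\le4d$ and $m/e\ge(1+6\delta)d$. For each $j\in[n]$, including $j=o$, fix $W_j\subseteq V_j$ of size $m$. For $J\in\Omega'$, let $r(z)=|N(z)\cap J|$ and
\[
n_{j,t}=|\{z\in W_j:r(z)=t\}| .
\]
We compare these numbers with the Poisson probabilities $\pi_t=1/(e\,t!)$. Let $D=\lfloor d\rfloor$, and for $0\le t\le D+1$ set
\[
x_{j,t}=\sum_{t'\ge t}(n_{j,t'}-m\pi_{t'})-\delta d .
\]
Then $x_{j,0}=-\delta d$ and $x_{j,D+1}\le-\delta d$. Since $\pi_{t-1}=t\pi_t$,
\begin{equation}\label{balance}
n_{j,t-1}-t\,n_{j,t}=(x_{j,t-1}-x_{j,t})+t(x_{j,t+1}-x_{j,t})\qquad(1\le t\le D).
\end{equation}
The \emph{deficit} of $j$ is $b_j=\max\{0,(1+4\delta)d-n_{j,0}\}$. As $x_{j,1}=m/e-n_{j,0}-\delta d$,
\begin{equation}\label{deficit}
b_j>0\quad\Rightarrow\quad x_{j,1}\ge b_j+\delta d .
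\end{equation}
Note that $b_o>0$ whenever $V_o$ is starved.

We use a smoothed positive part,
\[
\psi(x)=\ell\log(1+e^{x/\ell}),\qquad\ell=2\mu/\delta .
\]
This is convex, with $\psi(x)>\max\{0,x\}$, $0<\psi'<1$ and $0<(\log\psi')'<1/\ell$. Also
\begin{equation}\label{tiny}
\psi(-\delta d)\le\ell e^{-\delta d/\ell}=\ell d^{-4000}\le d^{-10}.
\end{equation}
The potential of $j$ is
\[
F_j=\sum_{t=1}^Dc_t\psi(x_{j,t}),\qquad\text{where}\quad c_t=\frac1{10}+\int_0^1v^{t-1}e^{-v}\,dv .
\]
We have $0<c_t\le c_1=1.1-1/e\in(0.5,0.74)$, so \eqref{deficit} gives
\begin{equation}\label{bigF}
b_j>0\quad\Rightarrow\quad F_j\ge\delta d/2 .
\end{equation}
The integrals $\gamma_t=c_t-1/10$ satisfy $\gamma_1=1-1/e$ and $\gamma_{t+1}=t\gamma_t-1/e$. It follows that
\begin{equation}\label{adjoint}
c_{t+1}-(t+1)c_t+(t-1)c_{t-1}=-\one_{\{t=1\}}-\tfrac1{10}\qquad(t\ge1),
\end{equation}
with the last term on the left absent when $t=1$. (Apart from the $1/10$, this is the Stein equation for the Poisson distribution in difference form; cf.\ \cite{BHJ}.)

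\begin{claim}\label{Cone}
For each $j$,
\[
\sum_{t=1}^Dc_t\psi'(x_{j,t})(n_{j,t-1}-t\,n_{j,t})\le-b_j-\tfrac1{10}F_j+d^{-8}.
\]
\end{claim}

\begin{proof}
Write $\psi_t=\psi(x_{j,t})$. By \eqref{balance} and convexity, the left side is at most
\[
\sum_{t=1}^Dc_t\big[(\psi_{t-1}-\psi_t)+t(\psi_{t+1}-\psi_t)\big].
\]
By \eqref{adjoint}, for $1\le t\le D$ the coefficient of $\psi_t$ here is at most $-\one_{\{t=1\}}-1/10$. The remaining terms, $c_1\psi_0+Dc_D\psi_{D+1}$, total at most $d^{-8}$ by \eqref{tiny}. Finally, $\psi_1\ge b_j$ by \eqref{deficit}, and $\sum_{t=1}^D\psi_t\ge F_j$.
\end{proof}

\subsection{Clusters}
Say $j,k\in[n]$ are \emph{close} if $j=k$ or some vertex has neighbors in both $W_j$ and $W_k$. Each $j$ is close to at most $md^2+1\le5d^3$ indices. For $Z\subseteq[n]$, let $K(Z)$ be the set of indices close to some member of $Z$, and let
\[
\partial Z=\{k\notin K(Z):\ V_k\cap N(W_j)\ne\emptyset\ \text{ for some }j\in K(Z)\}.
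\]
Let $\cZ$ be the smallest family that contains $\{o\}$, and contains $Z\cup\{k\}$ whenever $Z\in\cZ$ and $k\in\partial Z$. (These sets play the role of the $2$-trees of \cite{Alon}.) None of these definitions involves $J$.

Distinct members of a set $Z\in\cZ$ are not close. Each $Z\in\cZ$ spans an out-tree rooted at $o$ in the digraph that joins $j$ to the members of $\partial\{j\}$, and this digraph has out-degrees at most $5d^3\cdot md\le20d^5$. So
\begin{equation}\label{count}
|\{Z\in\cZ:|Z|=t\}|\le d^{6t}.
\end{equation}

Set
\[
\theta=100\log d,\qquad\kappa_0=\delta/2,\qquad\kappa=\frac{4\theta}{\delta d},
\]
so that $\kappa\mu=\kappa_0/10$. For $Z\in\cZ$, let
\[
X_Z=\sum_j\omega_jF_j,\qquad\text{where}\quad\omega_j=\frac{\kappa_0}{d}\one_{\{j\in K(Z)\}}+\kappa\one_{\{j\in Z\}} .
\]
A vertex has neighbors in $W_j$ for at most one $j\in Z$. So for every vertex $y$,
\begin{equation}\label{load}
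\sum_j\omega_j|N(y)\cap W_j|\le\kappa_0+\kappa\mu=1.1\kappa_0 .
\end{equation}

\begin{claim}\label{Cdrift}
For each $Z\in\cZ$,
\[
e^{-X_Z}\,\cL e^{X_Z}\le-\frac d{10}X_Z+|Z|+d\,|\{k\in\partial Z:b_k>0\}| .
\]
\end{claim}

\begin{proof}
Fix $J$. A \emph{move} is a vertex $y\notin J\cup S\cup V_o$ with $r(y)=0$. If $y\in V_k$, the move replaces $J_k$ by $y$. It changes $x_{j,t}$ by $\Delta^+_{j,t}(y)-\Delta^-_{j,t}(y)$, where
\begin{align*}
\Delta^+_{j,t}(y)&=|\{z\in W_j\cap N(y)\sm N(J_k):r(z)=t-1\}|,\\
\Delta^-_{j,t}(y)&=|\{z\in W_j\cap N(J_k)\sm N(y):r(z)=t\}| .
\end{align*}
Both numbers are at most $\mu$, and $\psi'$ changes by a factor at most $e^{\delta/2}$ over a distance $\mu$. So by the mean value theorem the move increases $X_Z$ by at most $P^+-P^-$, where
\[
P^\pm=e^{\pm\delta/2}\sum_j\sum_{t=1}^D\omega_jc_t\psi'(x_{j,t})\Delta^\pm_{j,t}(y).
\]
By \eqref{load}, $0\le P^\pm\le e^{\delta/2}\cdot0.74\cdot1.1\kappa_0\le\delta/2$. A second use of the mean value theorem gives $e^{P^+-P^-}-1\le e^{\delta/2}P^+-e^{-\delta/2}P^-$. Summing over moves,
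\begin{equation}\label{linear}
e^{-X_Z}\cL e^{X_Z}\le\sum_j\sum_{t=1}^D\omega_jc_t\psi'(x_{j,t})\Big[e^{\delta}\sum_y\Delta^+_{j,t}(y)-e^{-\delta}\sum_y\Delta^-_{j,t}(y)\Big].
\end{equation}

Let $\rho=e^\delta d$. Since degrees are at most $d$,
\[
e^\delta\sum_y\Delta^+_{j,t}(y)\le\rho\,n_{j,t-1}.
\]
Now suppose $z\sim J_k$. Each $y\in W_k\sm(S\cup N(z))$ with $r(y)=0$ is a move that decreases $r(z)$. The number of these is at least $n_{k,0}-3\mu\ge(1+3\delta)d-b_k$. As $1+3\delta\ge e^{2\delta}$, it follows that
\[
e^{-\delta}\sum_y\Delta^-_{j,t}(y)\ge\rho\,t\,n_{j,t}-\sum_{k\ne o}b_k\,|\{z\in W_j\cap N(J_k):r(z)=t\}| .
\]
Insert these two bounds in \eqref{linear} and use Claim~\ref{Cone}, to get
\begin{equation}\label{two}
e^{-X_Z}\cL e^{X_Z}\le\rho\sum_j\omega_j\Big(-b_j-\frac{F_j}{10}+d^{-8}\Big)+0.74\sum_{k\ne o}b_k\sum_j\omega_j|N(J_k)\cap W_j| .
\end{equation}

In the last term only $k\in K(Z)\cup\partial Z$ contribute, and by \eqref{load} each contributes at most $\kappa_0b_k$. For $k\in K(Z)$ this is cancelled by the term $-\rho\omega_kb_k$, since $\rho\omega_k\ge\kappa_0$. For $k\in\partial Z$ we use $\kappa_0b_k\le d$. Finally, $\rho\ge d$ and $\rho d^{-8}\sum_j\omega_j\le\rho d^{-8}|K(Z)|\le|Z|$. So \eqref{two} gives the claim.
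\end{proof}

\subsection{Proof of \eqref{goal}}
Let
\[
w_Z=\exp(X_Z-\theta|Z|),\qquad w=\sum_{Z\in\cZ}w_Z,\qquad\Phi=1+w .
\]
Suppose $k\in\partial Z$ and $b_k>0$. Adding $k$ to $Z$ decreases no $\omega_j$, so by \eqref{bigF},
\[
X_{Z\cup\{k\}}\ge X_Z+\kappa F_k\ge X_Z+2\theta .
\]
Thus $w_Z\le e^{-\theta}w_{Z\cup\{k\}}$. A given $Z'\in\cZ$ has the form $Z\cup\{k\}$ in at most $|Z'|$ ways, and $de^{-\theta}\le1$. So summing Claim~\ref{Cdrift} over $\cZ$ gives
\[
\cL w\le\sum_{Z\in\cZ}w_Z\Big(-\frac d{10}X_Z+2|Z|\Big).
\]

If $X_Z\ge\theta|Z|/2$, the bracket is at most $-4d\log d$. Every other $Z$ has $w_Z\le d^{-50|Z|}$, and its bracket is at most $2|Z|$. So by \eqref{count},
\[
\cL w+(4d\log d)\,w\le\sum_{t\ge1}d^{-44t}(2t+4d\log d)\le1 .
\]
Therefore
\[
-\frac{\cL\Phi}{\Phi}\ge(4d\log d)\frac{w}{1+w}-1 .
\]
If $V_o$ is starved, then \eqref{bigF} gives $X_{\{o\}}\ge2\theta$, and so $w\ge1$. This proves \eqref{goal} and Lemma~\ref{Lstarve}.\qed

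\section{Hardness}\label{Hard}

Here we prove Theorem~\ref{Tdown}. We first show that a tree can make one color at its root as likely as we please.

Define rooted trees $\Lambda_t$, with lists of size $s$, as follows. The list of the root consists of one \emph{special} color and $s-1$ \emph{ordinary} ones. The tree $\Lambda_0$ is just its root. To form $\Lambda_{t+1}$, take a new root, and for each of its ordinary colors $\gamma$ join it to the roots of $d$ copies of $\Lambda_t$ with special color $\gamma$. The ordinary colors of different vertices are always distinct.

An ordinary color has color degree at most $d$. A special color has color degree $1$, except at the root, where it has color degree $0$.

Let $A_t$ and $B_t$ count the colorings of $\Lambda_t$ in which the color of the root is special and ordinary, respectively. Then $A_0=1$, $B_0=s-1$, and
\[
A_{t+1}=(A_t+B_t)^{d(s-1)},\qquad B_{t+1}=(s-1)B_t^d(A_t+B_t)^{d(s-2)} .
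\]
So $\lambda_t=A_t/B_t$ satisfies $\lambda_{t+1}=(1+\lambda_t)^d/(s-1)$. But
\[
\min_{\lambda>0}\frac{(1+\lambda)^d}{\lambda}=(d-1)\Big(1+\frac1{d-1}\Big)^d>e(d-1)\ge s-1 .
\]
Hence $\lambda_t\to\infty$.

Now let $K$ be a graph of maximum degree at most $d$. Form $G$ by making each vertex of $K$ the root of its own copy of $\Lambda_t$, with the same special color $0$ at all these roots. The color degrees of $G$ are at most $d$. The vertices of $K$ colored $0$ form an independent set, and each independent set $M$ of $K$ arises from exactly
\begin{equation}\label{hardcore}
B_t^{|V(K)|}\lambda_t^{|M|}
\end{equation}
colorings. So we have simulated the hard-core model on $K$ with an arbitrarily large fugacity. We will always take $t$ constant, so that $n$ is a constant multiple of $|V(K)|$. What remains is standard (cf.\ \cite{LV,DFJ}).

\medskip\noindent
\emph{Proof of} (a). Let $K$ have $N$ vertices, maximum degree at most $3$, and independence number $\alpha$. For some fixed $\zeta>0$ it is NP-hard to approximate $\alpha$ within a factor $1+\zeta$ \cite{AK}.

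For $\lambda_t>1$, \eqref{hardcore} shows that the number of colorings, divided by $B_t^N$, lies between $\lambda_t^\alpha$ and $2^N\lambda_t^\alpha$. An estimate of the number of colorings within a factor $2^N$ thus determines $\alpha$ up to an additive error $2N/\log_2\lambda_t$. Since $\alpha\ge N/4$, this approximates $\alpha$ within a factor $1+\zeta$ once $t$ is a large enough constant.\qed

\medskip\noindent
\emph{Proof of} (b). Let $K$ be bipartite, with sides of size $N$ and an edge between any two sets of size at least $N/20$ on opposite sides. A union of $d$ random perfect matchings fails to have this property with probability at most $4^N(19/20)^{dN/20}$, so such a $K$ exists if $d$ is a large enough constant. Choose $t$ with $\lambda_t\ge16$.

Partition the colorings into $\Omega_-,\Omega_0,\Omega_+$ according to the sign of the difference between the numbers of vertices colored $0$ on the two sides. In $\Omega_0$, fewer than $N/10$ vertices are colored $0$. So by \eqref{hardcore},
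\[
\frac{|\Omega_0|}{|\Omega_\pm|}\le\frac{4^N\lambda_t^{N/10}}{\lambda_t^N}\le3^{-N}.
\]
No step of the dynamics joins $\Omega_-$ to $\Omega_+$. The indicator of the smaller of these two sets, say $\Omega_+$, therefore has Dirichlet form at most $\pr(\Omega_0)$ and variance at least $\pr(\Omega_+)/2$. So the relaxation time is at least $3^N/2$.\qed

\section{Discussion}\label{Disc}

The trees $\Lambda_t$ also show that $e$ is the right constant for the probability bound in Corollary~\ref{Cmain}(a). Above the threshold, no color has probability more than $1/d$ at any vertex. Below it, a color can have probability arbitrarily close to $1$.

Theorem~\ref{Tdown} applies to independent transversals as well. For large $d$ and part sizes between $2d+1$ and $e(d-1)+1$, the Glauber dynamics is irreducible by Theorem~\ref{TBKO}, but it need not mix in polynomial time. So the connectivity theorem of \cite{BKO} has no rapid-mixing counterpart at the same threshold.

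We have not determined the threshold for graphs of unrestricted local degree. There a single move can block a constant fraction of a part, so the number of free vertices is not concentrated, and the proofs of both Lemmas~\ref{Lpairs} and \ref{Lstarve} break down. We expect that the answer is nevertheless the same.

\begin{conj}
For fixed $\eps>0$ and large $d$, there is an FPRAS for the number of independent transversals in graphs of maximum degree at most $d$ with parts of size at least $(e+\eps)d$.
\end{conj}

It would also be interesting to know whether the mixing time in Theorem~\ref{Tup} is $O(n\log n)$.

\begin{thebibliography}{99}

\bibitem{AK} P.~Alimonti and V.~Kann, Some APX-completeness results for cubic graphs, \emph{Theoret. Comput. Sci.} \textbf{237} (2000), 123--134.

\bibitem{Alon} N.~Alon, A parallel algorithmic version of the local lemma, \emph{Random Structures Algorithms} \textbf{2} (1991), 367--378.

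\bibitem{BBCG} D.~Bakry, F.~Barthe, P.~Cattiaux and A.~Guillin, A simple proof of the Poincar\'e inequality for a large class of probability measures, \emph{Electron. Commun. Probab.} \textbf{13} (2008), 60--66.

\bibitem{BHJ} A.~D.~Barbour, L.~Holst and S.~Janson, \emph{Poisson Approximation}, Oxford University Press, 1992.

\bibitem{Boban} M.~Boban, X.~Chen, W.~Feng, H.~Guo, J.~Liu, K.~Liu, X.~Yang and X.~Zhang, Optimal mixing of Glauber dynamics for multi-spin systems near the tree uniqueness threshold, arXiv:2612.26738.

\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, \emph{J. Funct. Anal.} \textbf{232} (2006), 222--258.

\bibitem{BKO} P.~Buys, R.~J.~Kang and K.~Ozeki, Reconfiguration of independent transversals, \emph{Random Structures Algorithms} (2025).

\bibitem{CL} X.~Chen and K.~Liu, A spectral local-to-global principle for spin systems on graphs with girth at least five, arXiv:2608.25491.

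\bibitem{DFJ} M.~Dyer, A.~Frieze and M.~Jerrum, On counting independent sets in sparse graphs, \emph{SIAM J. Comput.} \textbf{31} (2002), 1527--1541.

\bibitem{GGHSV} Galanis, Guo, He, \v{S}tefankovi\v{c} and Vigoda, NP-hardness for colorings and antiferromagnetic Potts models on bounded-degree bipartite graphs, arXiv:2612.22636.

\bibitem{GSV} A.~Galanis, D.~\v{S}tefankovi\v{c} and E.~Vigoda, Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region, \emph{J. ACM} \textbf{62} (2015), Art.~50.

\bibitem{Haxell} P.~E.~Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} \textbf{10} (2001), 345--347.

\bibitem{Jerrum} M.~Jerrum, A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph, \emph{Random Structures Algorithms} \textbf{7} (1995), 157--165.

\bibitem{LS} P.-S.~Loh and B.~Sudakov, Independent transversals in locally sparse graphs, \emph{J. Combin. Theory Ser. B} \textbf{97} (2007), 904--918.

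\bibitem{LV} M.~Luby and E.~Vigoda, Fast convergence of the Glauber dynamics for sampling independent sets, \emph{Random Structures Algorithms} \textbf{15} (1999), 229--241.

\bibitem{Mizgerd} C.~Mizgerd, The Glauber dynamics mixes rapidly on $(\Delta+2)$-colorings, arXiv:2612.51126.

\bibitem{RS} B.~Reed and B.~Sudakov, Asymptotically the list colouring constants are 1, \emph{J. Combin. Theory Ser. B} \textbf{86} (2002), 27--37.

\bibitem{Vigoda} E.~Vigoda, Improved bounds for sampling colorings, \emph{J. Math. Phys.} \textbf{41} (2000), 1555--1569.

\end{thebibliography}

\end{document}
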